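\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The smoothness threshold for payoff-based learning in concave games, via relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can players who see nothing but their own payoffs follow a rule that makes their actions converge to a Nash equilibrium in every concave game?
We show that the answer depends on the regularity of the payoffs, and we locate the threshold: such a rule exists for a Denjoy--Carleman class of payoffs if and only if the class is quasianalytic.
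On the negative side, every rule, whatever its memory and randomization, fails in some infinitely differentiable three-player game, even with noiseless payoffs and even for time averages.
On the positive side, one rule converges almost surely, at a polynomial rate and under noise, in all quasianalytic (in particular, all real-analytic) games, with no assumption of monotonicity, genericity, or isolated equilibria.
The rule has each player accept any near-maximizer of an estimated payoff, and it adaptively finds a relaxation rate slow enough to absorb the errors of the other players.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The theory of learning in games asks whether equilibrium can emerge among agents who do not know the game they are playing.
In many applications, such as firms choosing quantities or transmitters choosing power levels, actions are continuous and an agent observes only its own payoff.
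The basic model for these applications is the \emph{concave game} \cite{Rosen}, in which a Nash equilibrium always exists.

The literature on learning in such games has two parts.
Some authors prove convergence of particular algorithms in games with special structure \cite{BLM,TK,BBF}.
Others prove that particular families of dynamics cannot converge in all games \cite{HM03,HMC,MPPS}.
Between the two lies the problem of identifying the classes of games in which learning can converge at all; see the recent survey \cite{Mer}.
This paper solves that problem on the standard scale of smoothness classes, with no restriction on the learning rule.

\medskip

Our setting is the following.
A \emph{game} has players $i=1,\ldots,N$, action sets $X_i\subseteq\R^{d_i}$ which are compact, convex, and semialgebraic with non-empty interior, and payoff functions $u_i$ which are smooth on a neighborhood of $X:=\prod_i X_i$.
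It is \emph{concave} if each $u_i$ is concave in $x_i$ on $X$.
Write $\nabla_i$ for the gradient in $x_i$, and define the \emph{gap}
\begin{equation*}
\Gamma_i(y,v):=\max_{z\in X_i}\langle v,z-y\rangle\ge 0,\qquad y\in X_i,\ v\in\R^{d_i}.
\end{equation*}
A profile $x\in X$ is a \emph{first-order equilibrium} if $\Gamma_i(x_i,\nabla_iu_i(x))=0$ for all $i$.
Every game has one \cite{HS}, and in a concave game the first-order equilibria are exactly the Nash equilibria.

In period $t=1,2,\ldots$, each player chooses $a_{i,t}\in X_i$ and then observes
\begin{equation}\label{eqn:feedback}
R_{i,t}=u_i(a_t)+\xi_{i,t}.
\end{equation}
Conditionally on everything drawn or played up to and including $a_t$, the noise $\xi_{i,t}$ has mean zero and variance bounded by an unknown constant.
We say that payoffs are \emph{exact} if $\xi_{i,t}=0$.
A \emph{payoff-based rule} for player $i$ chooses $a_{i,t}$ as a measurable function of $t$, of $(a_{i,s},R_{i,s})_{s<t}$, and of private randomness.
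It may depend on $X_i$, but not on the payoff functions.
The goal is that, almost surely,
\begin{equation}\label{eqn:goal}
a_t\to x^*\quad\textrm{for some (possibly random) Nash equilibrium }x^*.
\end{equation}
We have two reasons to focus on \eqref{eqn:goal}:
\begin{itemize}
\item It says that the players eventually settle down. If one knows only that $a_t$ approaches the set of equilibria, then play may drift through that set forever.
\item The two notions agree when the equilibrium is unique, and \eqref{eqn:goal} is the guarantee which is proved in that case \cite{BLM}. It is natural to ask how far the same guarantee extends.
\end{itemize}

Let us review what is known.
Bravo, Leslie, and Mertikopoulos \cite{BLM} prove \eqref{eqn:goal} for strictly monotone games, Tatarenko and Kamgarpour \cite{TK} treat merely monotone games by regularization, and Bervoets, Bravo, and Faure \cite{BBF} cover further classes, including potential games and games with strategic complements.
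For finite games, the regret testing of Foster and Young \cite{FY} works for two players, and the version of Germano and Lugosi \cite{GL} converges almost surely for any number of players if the game is generic.
The negative results of \cite{HM03,HMC,MPPS} concern deterministic dynamical systems or stochastic approximation schemes, and additional memory and randomization can circumvent such results \cite{HM06}.
Babichenko \cite{Bab} proves an impossibility theorem for arbitrary payoff-based rules, but it concerns pure equilibria of finite games.
To our knowledge, the published results neither give \eqref{eqn:goal} for all polynomial concave games nor exclude it for all smooth ones.

The difficulty is already visible in the game
\begin{equation*}
u_1(x,y)=-(x-\theta)^{2p},\qquad u_2(x,y)=y\,(x-\theta),\qquad x,y\in[-1,1],
\end{equation*}
where $|\theta|<1$ and $p$ is a positive integer. Its equilibria form the segment $\{\theta\}\times[-1,1]$.
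If the first player approaches $\theta$ from both sides, then the exact best response of the second player jumps between $-1$ and $1$ forever.
The best response set at the limit is much larger than the best response sets along the way.

Blanchard and Jaffe \cite{BJ}, building on \cite{Sch}, met the same phenomenon when estimating Fr\'echet mean sets: empirical minimizers can miss most of the population minimizers.
Their remedy is \emph{relaxation}. One keeps all near-minimizers, with a tolerance that vanishes more slowly than the estimation error, and one chooses this tolerance adaptively.
We carry their idea over to games, where it meets a new obstacle.
The error to be absorbed is now the distance of the \emph{other players} from their limits.
It decays at an unknown rate (in the example, one depending on $p$), and this rate depends in turn on the relaxation used by those players.
We are thus led to the following:

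\begin{question}\label{q:main}
For which smoothness classes of payoff functions is there a payoff-based rule that achieves \eqref{eqn:goal} in every concave game of the class?
\end{question}

We answer this question for all Denjoy--Carleman classes.
Whenever any rule achieves \eqref{eqn:goal} throughout such a class, adaptive relaxation does.

\section{Main results}\label{sec:main}

We first recall the scale of smoothness on which our results are stated.

\begin{definition}
A \emph{weight sequence} is a sequence $M=(M_q)_{q\ge0}$ with $1=M_0\le M_1$ such that $M_q/q!$ is log-convex.
A function $f$ is \emph{of class $C^M$} on a compact set if, on some open neighborhood of that set, it is infinitely differentiable and satisfies $|\partial^\nu f|\le A^{|\nu|+1}M_{|\nu|}$ for some constant $A$ and all multi-indices $\nu$.
A game is of class $C^M$ if every $u_i$ is of class $C^M$ on $X$.
The class is \emph{quasianalytic} if
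\begin{equation}\label{eqn:DC}
\sum_{q\ge0}\frac{M_q}{M_{q+1}}=\infty.
\end{equation}
\end{definition}

The choice $M_q=q!$ gives the real-analytic functions, which satisfy \eqref{eqn:DC}.
The Gevrey classes $M_q=(q!)^s$ with $s>1$ do not.
On a finer scale, $M_q=q!\,(\log(q+e))^{sq}$ with $s\ge 0$ satisfies \eqref{eqn:DC} exactly when $s\le1$.

Our first result is an impossibility theorem.
To make it as strong as possible, we let each player announce after period $t$ a \emph{report} $\hat a_{i,t}\in X_i$, which may be any measurable function of its own history and private randomness.
The action itself, its time average, and the mean of a mixed strategy are all reports.

\begin{theorem}\label{thm:negative}
Let $M$ be a weight sequence for which \eqref{eqn:DC} fails, and consider either of the following settings, with all action sets equal to $[-1,1]$:
\begin{itemize}
\item[(i)] three players and exact payoffs;
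\item[(ii)] two players and independent standard Gaussian noise.
\end{itemize}
Then, for any payoff-based rules and any reports, there is a concave game of class $C^M$ in which
\begin{equation*}
\P(\hat a_t\textrm{ converges to a Nash equilibrium})<\frac34.
\end{equation*}
\end{theorem}

The proof is given in Subsection~\ref{subsec:negative}.
In particular, no payoff-based rule achieves \eqref{eqn:goal} in all $C^\infty$ concave games, and neither does any averaging of its actions.
The players may use different rules, and no bound is placed on their memory or computing power.
Splitting $3j$ players into triples that play separate games reduces the bound in (i) to $(3/4)^j$.

Our second result shows that the failure of \eqref{eqn:DC} is the only obstruction.

\begin{theorem}\label{thm:positive}
Suppose that all players use Algorithm~\ref{alg:rule} in a game which is of class $C^M$ for some weight sequence satisfying \eqref{eqn:DC}, with feedback \eqref{eqn:feedback}.
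Then, almost surely, there are a first-order equilibrium $x^*$ and an exponent $\gamma>0$ such that
\begin{equation*}
\|a_t-x^*\|=O(t^{-\gamma})\qquad\textrm{as }t\to\infty.
\end{equation*}
If the game is concave, then $x^*$ is a Nash equilibrium.
\end{theorem}

The proof is given in Subsection~\ref{subsec:positive}.
The limit, the exponent, and the implied constant may be random.
The rule uses only the player's own action set and the period count. It does not depend on $M$, on the noise level, or on the number of players.
The convergence is that of the realized actions, all experiments included.
Together, the two theorems answer Question~\ref{q:main}:

\begin{corollary}
For a weight sequence $M$, there is a payoff-based rule achieving \eqref{eqn:goal} in every concave game of class $C^M$ if and only if \eqref{eqn:DC} holds.
This is true both for exact payoffs and for the noisy feedback \eqref{eqn:feedback}.
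\end{corollary}

Let us say a few words about the proofs.
For Theorem~\ref{thm:positive}, each player has an integer \emph{level} which indexes its relaxation rate, and it raises this level whenever the current rate proves too fast.
Quasianalyticity enters twice.
It makes relaxed equilibrium sets polynomially close to exact ones, and it makes any influence of one player on another visible at every location and every scale.
We use these facts to show that no group of players can raise its levels forever.
For Theorem~\ref{thm:negative}, flat functions let us move the target of one player again and again, each time just after another player has reacted to it.
This diagonal argument is in the spirit of the impossibility proofs for tests with finitely many errors \cite{Cover,DP}.

\medskip

Some questions remain.
First, Theorem~\ref{thm:negative} concerns convergence to a point. It does not exclude a rule for which the distance from $a_t$ to the set of equilibria vanishes in every smooth concave game.
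Second, we have not optimized the exponent in Theorem~\ref{thm:positive}, and our proof does not show that it can be taken deterministic.
Third, our rule relies on the players starting in the same period, and it would be interesting to remove this assumption.

\section{The learning rule and its applications}\label{sec:rule}

All norms on Euclidean spaces are maximum norms.
By an affine change of its own coordinates, each player arranges that $[-1,1]^{d_i}\subseteq X_i$; this affects neither the smoothness class nor the equilibria.

Time is divided according to a fixed schedule.
\emph{Epoch} $k\ge1$ consists of \emph{stages} $m=1,\ldots,k$.
Each stage consists of $2^k$ \emph{trials}.
Each trial consists of one \emph{test block} followed by $2^k$ \emph{rounds} of two blocks each, and every block lasts $n_k:=2^{7k}$ periods.
Stage $m$ of epoch $k$ uses the parameters
\begin{equation}\label{eqn:parameters}
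\tau_{k,m}:=\frac{2^{-k/m}}{m},\qquad
\eta_{k,m}:=2^{-k/m^2},\qquad
\eps_{k,m}:=m\,\eta_{k,m},\qquad
\rho_{k,m}:=m^2\,2^{-k/m^3}.
\end{equation}
These are the detection threshold, the size of the experiments, the relaxation scale, and the search radius, respectively.
We drop the subscripts when they are clear.
Note that $\tau\le\eta<1$, that $\eta\ge2^{-k}$, and that $\eta$ and $\rho$ increase with $m$.

\begin{algorithm}[t]
\caption{The rule of player $i$. Between epochs, it retains only an anchor $b\in X_i$ and a level $\ell$. All draws are independent.}\label{alg:rule}
\begin{algorithmic}[1]
\State $b\gets0$, $\ell\gets1$
\For{each epoch $k=1,2,\ldots$}
  \State become \emph{unsettled}
  \For{each stage $m=1,\ldots,k$ and each trial of that stage}
    \If{settled}
      \State play $b$ throughout the trial
    \Else
      \State draw a candidate $y$ uniformly from $\{x\in X_i:\|x-b\|\le\rho\}$
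      \State in each period $t$ of the test block, draw $\sigma_t$ uniformly from $\{-1,1\}^{d_i}$ and play $(1-\eta)y+\eta\sigma_t$
      \State $\hat v\gets(n_k\eta)^{-1}\sum_tR_{i,t}\,\sigma_t$, the sum being over the test block
      \State become \emph{calm} if $m\ge\ell$ and $\Gamma_i(y,\hat v)\le\eps$, and \emph{alarmed} otherwise\label{line:test}
      \For{each round}
        \State draw $z$ and $z'$ uniformly from $X_i$
        \State in the first block, play $(1-\eta)y+\eta z$
        \State in the second block, play $(1-\eta)y+\eta z$ if calm, and $(1-\eta)y+\eta z'$ if alarmed
        \State become alarmed if the average payoffs of the two blocks differ by more than $\tau$
      \EndFor
      \State \textbf{if} calm \textbf{then} $b\gets y$, $\ell\gets m$, and become \emph{settled}
    \EndIf
  \EndFor
  \State \textbf{if} unsettled \textbf{then} $\ell\gets k$
\EndFor
\end{algorithmic}
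\end{algorithm}

The rule is stated in Algorithm~\ref{alg:rule}.
The test in line~\ref{line:test} asks whether the candidate is an $\eps$-near-maximizer of the estimated linearized payoff.
A player who rejects its candidate changes its action between the two blocks of each round, and a player who notices the resulting change in its own payoff starts doing the same.
Passing to a later stage slows the relaxation rate and widens the search.

Several ingredients have precedents.
Testing a candidate up to a tolerance and redrawing it upon failure is regret testing \cite{FY}, and shrinking the search region comes from \cite{GL}.
Spreading discontent through changes in payoffs comes from \cite{Young,MYP}, where the game is assumed to be interdependent.
The estimator $\hat v$ is a one-point gradient estimator as in \cite{FKM}.
What is new is the family of rates \eqref{eqn:parameters} and the way the players select from it, which removes the need for genericity and interdependence.

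\subsection{Oligopoly}

Suppose that firm $i$ chooses a quantity $x_i\in[0,\kappa_i]$ and earns $x_iP(\sum_jx_j)-c_i(x_i)$, where the inverse demand $P$ and the costs $c_i$ are real-analytic near the relevant intervals and each profit is concave in the firm's own quantity.
By Theorem~\ref{thm:positive}, firms that observe only their own noisy profits converge almost surely to a Cournot equilibrium.
The game need not be monotone or have a potential, and its equilibria need not be isolated.

\subsection{Min-max problems}

Suppose that $N=2$ and $u_1=-u_2=f$, where $f$ is real-analytic but otherwise arbitrary.
Gradient-based schemes can be attracted to cycles containing no equilibrium, even for polynomial $f$ \cite{HMC}, while the convergent method of \cite{DGSZ} is centralized, uses second derivatives, and assumes non-degeneracy conditions.
Theorem~\ref{thm:positive} gives convergence to a first-order equilibrium for every such $f$, from noisy function values alone.
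In both applications the point is that convergence is possible; the rule is far too slow for practical use.

\section{Proof of results}\label{sec:proofs}

Subsection~\ref{subsec:facts} states the published results that we use, Subsection~\ref{subsec:relaxed} studies relaxed equilibrium sets, and Subsection~\ref{subsec:prob} contains the probabilistic estimates.
The two theorems are proved in Subsections~\ref{subsec:positive} and~\ref{subsec:negative}.

\subsection{Basic facts}\label{subsec:facts}

Every weight sequence is log-convex and satisfies $M_q\ge qM_{q-1}$ and $M_qM_{q'}\le M_{q+q'}$.
The class $C^M$ is preserved by sums and by composition with affine maps.
When \eqref{eqn:DC} holds, we use the following two facts.

\begin{itemize}
\item[(F1)] \emph{Unique continuation.} By the Denjoy--Carleman theorem \cite[Theorem~1.3.8]{Hor}, a function of class $C^M$ on an interval, all of whose derivatives vanish at one point, is identically zero.
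Restricting to segments, a function of class $C^M$ on a compact convex set which vanishes on a subset with non-empty interior vanishes on the whole set.
\item[(F2)] \emph{\L ojasiewicz inequality.} By \cite{RSW}, there is a polynomially bounded o-minimal expansion of the real field in which every function of class $C^M$ on a compact box is definable (with real parameters).
In such a structure, if $f$ and $g$ are continuous definable functions on a compact set and $g$ vanishes wherever $f$ does, then $|g|\le K|f|^\alpha$ for some $K<\infty$ and $\alpha\in(0,1]$ \cite[4.14]{DM}.
\end{itemize}

Semialgebraic sets are definable, and definability is preserved by differentiation, composition, and taking maxima or minima over definable sets.
Covering $X$ by the interiors of finitely many small boxes, we see that the payoffs of a game of class $C^M$ and their gradients are definable on $X$.

\subsection{Relaxed equilibrium sets}\label{subsec:relaxed}

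In this subsection we fix a game of a quasianalytic class, with player set $C$, profile space $X_C=\prod_{j\in C}X_j$, and payoffs $\psi_j$.
Let $E\ne\varnothing$ be its set of first-order equilibria.
Our first lemma is the analogue of the two-sided consistency of relaxed minimizers in \cite{BJ}: once the relaxation dominates the error, the test has neither false negatives nor false positives.

\begin{lemma}\label{lem:relax}
There are $K_0<\infty$ and $\alpha\in(0,1]$ with the following property.
Let $y\in X_C$, let $\|v_j-\nabla_j\psi_j(y)\|\le e$ for all $j\in C$, and let $\eps\ge K_0e$.
\begin{itemize}
\item[(i)] If $\dist(y,E)\le e$, then $\Gamma_j(y_j,v_j)\le\eps$ for all $j\in C$.
\item[(ii)] If $\Gamma_j(y_j,v_j)\le\eps$ for all $j\in C$, then $\dist(y,E)\le K_0\eps^\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $G(y):=\max_j\Gamma_j(y_j,\nabla_j\psi_j(y))$ is Lipschitz and definable on $X_C$, and its zero set is $E$.
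Each $\Gamma_j(y_j,\cdot)$ is Lipschitz, uniformly in $y_j$.
Hence, for some constant $L$,
\begin{equation*}
G(y)\le L\,\dist(y,E)\qquad\textrm{and}\qquad\Big|\max_j\Gamma_j(y_j,v_j)-G(y)\Big|\le Le.
\end{equation*}
This gives (i) when $K_0\ge2L$.
Under the hypothesis of (ii) it gives $G(y)\le2\eps$, and we conclude by applying (F2) to $f=G$ and $g=\dist(\cdot,E)$ and enlarging $K_0$.
\end{proof}

The second lemma says that influence can be detected by small experiments around any profile.

\begin{lemma}\label{lem:signal}
There are $c,p>0$ with the following property.
Suppose that $i\neq j$ and that $\psi_j$, as a function on $X_C$, depends on $x_i$.
Then, for all $y\in X_C$ and $\eta\in(0,1]$, there are $z,z'\in X_C$ which differ only in the action of player $i$ and satisfy
\begin{equation*}
\big|\psi_j((1-\eta)y+\eta z)-\psi_j((1-\eta)y+\eta z')\big|\ge c\,\eta^p.
\end{equation*}
\end{lemma}

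\begin{proof}
There are finitely many pairs $(i,j)$, so we may fix one.
Let $S(y,\eta)$ be the maximum of the left side over the allowed $z,z'$.
This is a continuous definable function on $X_C\times[0,1]$.
If $S(y,\eta)=0$ with $\eta>0$, then the function $(x,x_i')\mapsto\psi_j(x)-\psi_j(x_i',x_{-i})$ vanishes on a subset of $X_C\times X_i$ with non-empty interior.
By (F1) it then vanishes identically, contrary to the hypothesis.
So $\eta$ vanishes wherever $S$ does, and (F2) gives $\eta\le KS(y,\eta)^\alpha$.
\end{proof}

\subsection{Probabilistic estimates}\label{subsec:prob}

Suppose that all players use Algorithm~\ref{alg:rule}.
Let $D:=\sum_id_i$, let $\Delta\ge 2$ be the diameter of $X$, and let $b^k$ be the profile of anchors at the start of epoch $k$.
It is convenient to let settled players also draw $y$, $z$, and $z'$, as if they were unsettled with anchor $b_i^k$, and then discard the draws.
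The profiles of candidates in stage $m$ of epoch $k$ are then, given the history before the epoch, independent and uniform on the convex body
\begin{equation*}
B_{k,m}:=\{x\in X:\|x-b^k\|\le\rho_{k,m}\}.
\end{equation*}
To each test block we associate the box $Q=\prod_jQ_j\subseteq X$, where $Q_j:=(1-\eta)y_j+\eta[-1,1]^{d_j}$ if $j$ is unsettled and $Q_j:=\{b_j\}$ otherwise.
We also split the rounds of each trial into $N$ consecutive \emph{groups}, each with at least $\lfloor2^k/N\rfloor$ rounds.
A subset of a set is \emph{$\tau$-dense} if every point of the set is within distance $\tau$ of it.

\begin{lemma}\label{lem:good}
Almost surely, the following hold in all sufficiently late epochs $k$.
\begin{itemize}
\item[(a)] In each block of each round, the average payoff of each player $i$ is within $2^{-k}$ of $u_i(a)$, where $a$ is the constant profile played in that block.
\item[(b)] In each test block and for each unsettled player $i$, each coordinate of $\hat v_i$ is within $2^{-k}$ of a weighted average over $Q$ of the same coordinate of $\nabla_iu_i$.
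\item[(c)] In each stage $m\ge8D$, the profiles of candidates are $\tau$-dense in $B_{k,m}$.
\item[(d)] In each stage $m\ge8D$, the pairs $(z,z')$ drawn in each group of rounds are $\tau$-dense in $X\times X$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a test block and a coordinate $h$ of an unsettled player $i$.
Given the past, the conditional mean of $\eta^{-1}R_{i,t}\sigma_{t,h}$ is the expectation of $(u_i(a^+)-u_i(a^-))/(2\eta)$, where $a^\pm\in Q$ are the profiles obtained by setting $\sigma_{t,h}=\pm1$ and drawing all other signs at random.
The profiles $a^\pm$ differ by $2\eta$ in one coordinate, so this mean is an average over $Q$ of the corresponding partial derivative of $u_i$.
It is the same in every period of the block.
The conditional variance is $O(\eta^{-2})=O(4^k)$.
By orthogonality of martingale differences and Chebyshev's inequality, (b) fails in a given block with probability $O(16^k/n_k)=O(8^{-k})$.
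The same bound holds for (a).
Epoch $k$ has at most $3k4^k$ blocks, so (a) or (b) fails in it with probability $O(k2^{-k})$.

Next, let $B\subseteq\R^q$ be a convex body of diameter at most $\Delta$, with $q\le2D$, and put $\theta:=\tau/(2\Delta)$.
For $x\in B$, the set $(1-\theta)x+\theta B\subseteq B$ has relative volume $\theta^q$ and lies within $\tau/2$ of $x$.
Also, $B$ has a $(\tau/2)$-dense subset with at most $(3\Delta/\tau)^q$ points.
So $s$ independent uniform points fail to be $\tau$-dense in $B$ with probability at most
\begin{equation*}
(3\Delta/\tau)^{2D}\exp(-s\,\theta^{2D}).
\end{equation*}
For $8D\le m\le k$ we have $\tau^{2D}\ge k^{-2D}2^{-k/4}$, and in (c) and (d) we have $s\ge\lfloor2^k/N\rfloor$.
For large $k$ the last display is therefore at most $\exp(-2^{k/2})$, and it is used at most $k+Nk2^k$ times in epoch $k$.
The Borel--Cantelli lemma finishes the proof.
\end{proof}

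\subsection{Proof of the convergence theorem}\label{subsec:positive}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Fix an outcome for which the conclusion of Lemma~\ref{lem:good} holds.
The rest of the argument is deterministic. Constants may depend on the game and on the outcome, but not on $k$ or $m$.
Levels never decrease, and they are at most $k$ during epoch $k$.
Let $F$ be the set of players whose levels stay bounded, and let $I$ be the set of players whose levels tend to infinity.

\emph{Step 1: players in $F$ converge.}
Let $j\in F$ have final level $\ell_j$.
In every late epoch, $j$ settles at stage $\ell_j$, since otherwise its level would change.
Thus $\|b_j^{k+1}-b_j^k\|\le\rho_{k,\ell_j}$.
Moreover, the candidates that $j$ uses in epoch $k$, its actions, and its boxes $Q_j$ all lie within $\rho_{k,\ell_j}+\Delta\eta_{k,\ell_j}$ of $b_j^k$.
These bounds decay geometrically in $k$.
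So there are $x_F^*\in X_F$, $\beta\in(0,1]$, and $A<\infty$ such that, in every late epoch $k$, the used candidates, actions, and boxes of each $j\in F$ lie within
\begin{equation}\label{eqn:delta}
\delta_k:=A\,2^{-\beta k}
\end{equation}
of $x_j^*$.

In Steps 2--4 we assume that $I\neq\varnothing$ and derive a contradiction.

\emph{Step 2: an autonomous group.}
For distinct $i,j\in I$, draw an edge $i\to j$ if the function $x_I\mapsto u_j(x_I,x_F^*)$ on $X_I$ depends on $x_i$.
Let $C\subseteq I$ be a strongly connected component of this graph which receives no edge from $I\setminus C$.
For $j\in C$, we then have
\begin{equation*}
u_j(x_I,x_F^*)=\psi_j(x_C)\qquad\textrm{and}\qquad\nabla_ju_j(x_I,x_F^*)=\nabla_j\psi_j(x_C)\qquad\textrm{on }X_I,
\end{equation*}
where $\psi_j$ is obtained from $u_j$ by setting $x_F=x_F^*$ and $x_{I\setminus C}=0$.
The functions $\psi_j$ define a game of class $C^M$.
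Let $E,K_0,\alpha,c,p$ be given for this game by Subsection~\ref{subsec:relaxed}.
Let $L\ge1$ be a Lipschitz constant on $X$ for all $u_i$ and $\nabla_iu_i$, and put $K_1:=L\Delta+1$.
Choose an integer
\begin{equation}\label{eqn:m0}
m_0>\max\{8D,\ 1/\beta,\ 1/\alpha,\ p,\ 2K_0,\ K_0K_1,\ (2L+2)/c\}.
\end{equation}
For $m_0\le m\le k$ we have $\tau_{k,m}\ge k^{-1}2^{-k/m_0}$ and $1/m_0<\beta$.
Hence, for all large $k$ and all such $m$,
\begin{equation}\label{eqn:small}
L\delta_k+2^{-k}\le\tau/2.
\end{equation}
Also, $m\ge p$ gives $\eta^p\ge m\tau$, so that
\begin{equation}\label{eqn:large}
c\,\eta^p>(2L+2)\tau.
\end{equation}
From now on, $k$ is so large that Lemma~\ref{lem:good}, \eqref{eqn:delta}, and \eqref{eqn:small} apply, that every level in $C$ is at least $m_0$ at the start of the epoch, and that $k\ge2K_0K_1$.

Call a trial \emph{active} if it belongs to a stage $m\ge m_0$ and all of $C$ is unsettled at its start.
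In an active trial, Lemma~\ref{lem:good}(a,b) and \eqref{eqn:small} give, for every $j\in C$,
\begin{equation}\label{eqn:grad}
\|\hat v_j-\nabla_j\psi_j(y_C)\|\le L\Delta\eta+L\delta_k+2^{-k}\le K_1\eta,
\end{equation}
and they show that the average payoff of $j$ in each block of each round is within $\tau/2$ of $\psi_j(a_C)$.
Both estimates hold whatever the players in $I\setminus C$ are doing.

\emph{Step 3: unanimity.}
We claim that, in an active trial, all of $C$ settles if all of $C$ is calm after the test block, and that nobody in $C$ settles otherwise.

As long as all of $C$ is calm, $a_C$ is the same in the two blocks of a round.
The two averages of any $j\in C$ then differ by at most $\tau$, and nobody in $C$ becomes alarmed.
This proves the first half of the claim.

For the second half, suppose that at the start of a group of rounds some but not all members of $C$ are alarmed.
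By strong connectivity, there is an edge $i\to j$ in $C$ from an alarmed player to a calm one.
Take $z,z'$ from Lemma~\ref{lem:signal} with $y=y_C$.
By Lemma~\ref{lem:good}(d), the group contains a round in which the draws of $C$ are within $\tau$ of $(z,z')$.
In its first block, $a_C$ is within $\tau$ of $(1-\eta)y_C+\eta z$.
In its second block, $a_C$ is within $\tau$ of $(1-\eta)y_C+\eta z'$.
Indeed, $i$ is alarmed, and for every other $l\in C$ we have $z_l=z_l'$, so it does not matter whether $l$ is alarmed.
By \eqref{eqn:large}, the two averages of $j$ differ by at least $c\eta^p-2L\tau-\tau>\tau$.
So $j$ is alarmed by the end of the group.
Alarmed players stay alarmed for the rest of the trial and there are $N$ groups, so the claim follows.

\emph{Step 4: the levels in $C$ stop growing.}
No member of $C$ settles before stage $m_0$, because of its level.
By Step 3, the members of $C$ settle together or not at all.
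In fact they do settle.
At stage $m=k$, no level exceeds $m$ and $\eps\ge k/2\ge K_0K_1$.
Since $K_1\ge\Delta$, Lemma~\ref{lem:relax}(i) with $e=K_1$ shows that all of $C$ is calm after the test block of any active trial of that stage.

Let $m=m_k\ge m_0$ be the stage at which $C$ settles in epoch $k$.
In that trial, every member of $C$ passed the test in line~\ref{line:test}, and $\eps=m\eta\ge K_0K_1\eta$.
Thus \eqref{eqn:grad}, Lemma~\ref{lem:relax}(ii) with $e=K_1\eta$, and \eqref{eqn:m0} give
\begin{equation*}
\dist(b_C^{k+1},E)\le K_0\big(m2^{-k/m^2}\big)^\alpha\le K_0\,m\,2^{-k/m^3}\le\tfrac12m^2\,2^{-k/m^3}\le\rho_{k+1,m}.
\end{equation*}
So some point of $B_{k+1,m}$ has its $C$-coordinates in $E$.

In epoch $k+1$, all members of $C$ start at level $m$, so they do not settle before stage $m$.
By Lemma~\ref{lem:good}(c), stage $m$ contains a trial with $\dist(y_C,E)\le\tau\le K_1\eta$.
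If $C$ has not settled earlier in the stage, then this trial is active.
By \eqref{eqn:grad} and Lemma~\ref{lem:relax}(i), all of $C$ is calm after its test block, and by Step 3 all of $C$ settles.
Hence $m_{k+1}=m_k$ for all large $k$.
This contradicts $C\subseteq I$, and so $I=\varnothing$.

\emph{Step 5: the limit.}
Now Step 1 applies to all players and yields $x^*\in X$ with $\|a_t-x^*\|\le\delta_k$ throughout every late epoch $k$.
The first $k$ epochs last $O(2^{10k})$ periods in total, so $\|a_t-x^*\|=O(t^{-\beta/10})$.
Finally, fix $i$ and consider the trial of epoch $k$ in which $i$ settles.
As $k\to\infty$, its candidate $y_i$ tends to $x_i^*$, and Lemma~\ref{lem:good}(b) gives $\hat v_i\to\nabla_iu_i(x^*)$.
Since $\Gamma_i(y_i,\hat v_i)\le\eps_{k,\ell_i}\to0$, we get $\Gamma_i(x_i^*,\nabla_iu_i(x^*))=0$.
\end{proof}

\subsection{Proof of the impossibility theorem}\label{subsec:negative}

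Suppose that \eqref{eqn:DC} fails.
For a smooth function $f$ of at most three variables, each ranging over $(-2,2)$, put
\begin{equation*}
\|f\|_M:=\sup_\nu\frac{\sup|\partial^\nu f|}{2^{|\nu|}M_{|\nu|}}.
\end{equation*}
The functions of finite norm form a Banach space and are of class $C^M$ on the closed unit cube.
A product of such functions of distinct variables again has finite norm, because $M_qM_{q'}\le M_{q+q'}$.
We need the following standard building blocks, which are constructed in Appendix~\ref{sec:flat}.

\begin{lemma}\label{lem:flat}
Suppose that \eqref{eqn:DC} fails.
\begin{itemize}
\item[(i)] For each open interval $U\subseteq(-1,1)$ and each $c\in U$, there is a function $\chi$ with values in $[0,1]$ and support in $U$ which equals $1$ near $c$, and such that $\chi$ and $w\mapsto(w-c)\chi(w)$ have finite norm.
\item[(ii)] For each compact interval $J\subseteq[-1,1]$, there is a convex function $\varphi_J\ge0$ of finite norm whose zero set is exactly $J$.
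\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
We begin with (i). Write $w,x,y$ for the actions of the three players, and $\hat w_t,\hat x_t,\hat y_t$ for their reports.
Suppose, for a contradiction, that the reports converge to a Nash equilibrium with probability at least $3/4$ in every concave game of class $C^M$.
Put $\delta:=1/48$.

We construct games $H_k$ with payoffs $u_1(w)$, $u_2(w,x)$, $u_3(w,x,y)$ of finite norm, together with times $T_0<T_1<\cdots$, decreasing open intervals $V_k\subseteq(-1,1)$, and decreasing non-degenerate compact intervals $J_k\subseteq[-1,1]$, such that:
\begin{itemize}
\item[(P1)] $u_1''<0$ on $[-1,1]$, and the maximizer $c_k$ of $u_1$ lies in $V_k$;
\item[(P2)] $u_2$ is non-positive and concave in $x$, and $u_3$ is affine in $y$;
\item[(P3)] $u_2=u_3=0$ whenever $w\in V_k$ and $x\in J_k$;
\item[(P4)] if $k\ge1$, the event $A_k:=\{(-1)^k\hat y_{T_k}>1/2\}$ has probability at least $3/4-2\delta$ in $H_k$.
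\end{itemize}
We start from $u_1=-w^2$, $u_2=u_3=0$, $T_0=1$, $V_0=(-1,1)$, and $J_0=[-1,1]$.
Given $H_k$, we obtain $H_{k+1}$ by modifying the three payoffs in order.
Each modification carries a coefficient $\lambda>0$, which we take so small that the added term has norm at most $2^{-k}$.

\emph{The first player.}
The sets $\{w:0<|w-c_k|<r\}$ decrease to the empty set as $r\downarrow0$.
So we can choose $r>0$ such that $U:=(c_k-r,c_k+r)\subseteq V_k$ and such that, with $U_k:=U\setminus\{c_k\}$,
\begin{equation}\label{eqn:unseen}
\P_{H_k}(w_t\in U_k\textrm{ for some }t\le T_k)\le\delta.
\end{equation}
Add $\lambda(w-c_k)\chi(w)$ to $u_1$, where $\chi$ is given by Lemma~\ref{lem:flat}(i) for $U$ and $c_k$, and where $\lambda$ is also small enough to preserve $u_1''<0$.
The new derivative is positive at $c_k$ and negative at $c_k+r$, so the new maximizer $c_{k+1}$ lies in $(c_k,c_k+r)$.
Apply Lemma~\ref{lem:flat}(i) again to get $\tilde\chi$, supported in $(c_k,c_k+r)$ and equal to $1$ on an open interval $V_{k+1}\ni c_{k+1}$.
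Note that $V_{k+1}\subseteq U_k$.

\emph{The second player.}
Add $-\lambda\tilde\chi(w)\varphi_{J_k}(x)$ to $u_2$.
By (P2) and (P3), the set of maximizers of the new function $u_2(c_{k+1},\cdot)$ is exactly $J_k$.

\emph{The third player.}
The payoffs of the first two players do not depend on $y$, and they observe nothing else.
So the law of $\limsup_t\hat x_t$ is already determined by the new $u_1$ and $u_2$, whatever $u_3$ will be.
Among $48$ disjoint non-degenerate compact subintervals of $J_k$, choose one, $J_{k+1}$, to which this law gives mass at most $\delta$.
Add $(-1)^{k+1}\lambda\tilde\chi(w)\varphi_{J_{k+1}}(x)\,y$ to $u_3$.

This defines a concave game $H_{k+1}$ of class $C^M$ which satisfies (P1)--(P3).
Every Nash equilibrium of $H_{k+1}$ has $w=c_{k+1}$ and $x\in J_k$.
By (P3) for $H_k$, the payoff of the third player at such $(w,x)$ is $(-1)^{k+1}\lambda\varphi_{J_{k+1}}(x)\,y$.
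So every Nash equilibrium with $x\notin J_{k+1}$ has $y=(-1)^{k+1}$.
By our assumption and the choice of $J_{k+1}$, we have $\hat y_t\to(-1)^{k+1}$ with probability at least $3/4-\delta$ in $H_{k+1}$.
Hence (P4) holds for any large enough $T_{k+1}$, which completes the induction.

The payoffs of $H_k$ converge in norm to those of a concave game $H_\infty$ of class $C^M$.
The terms added in passing from $H_k$ to $H_{k+1}$ vanish unless $w\in U_k$, and all later terms vanish unless $w\in V_{k+1}\subseteq U_k$.
So $H_k$ and $H_\infty$ have the same payoffs at all profiles with $w\notin U_k$.
If we run the two games with the same private randomness, then their histories agree until $w_t$ first enters $U_k$.
By \eqref{eqn:unseen} and (P4),
\begin{equation}\label{eqn:Ak}
\P_{H_\infty}(A_k)\ge\frac34-3\delta\qquad\textrm{for all }k\ge1.
\end{equation}
It follows that $\P_{H_\infty}(A_k\cap A_{k+1})\ge1/2-6\delta=3/8$ for all $k\ge1$.
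By Fatou's lemma, $A_k\cap A_{k+1}$ occurs for infinitely many $k$ with probability at least $3/8$, and on this event $\hat y_t$ does not converge.
So the reports converge in $H_\infty$ with probability at most $5/8$, a contradiction.

For (ii), repeat the construction without the first player and the variable $w$, replacing $\tilde\chi$ by $1$.
The law of $\limsup_t\hat x_t$ still does not depend on $u_3$, and only the proof of \eqref{eqn:Ak} changes.
In passing from $H_k$ to $H_{k+1}$, take the coefficients so small that, in addition, each payoff changes by at most $\delta\,2^{-k-1}T_k^{-1/2}$ uniformly.
Then the payoffs of $H_k$ and $H_\infty$ differ by at most $\delta T_k^{-1/2}$.
The first $T_k$ periods contain $2T_k$ Gaussian observations, so by the chain rule the relative entropy between the two laws of these periods is at most $2T_k\cdot\delta^2/(2T_k)=\delta^2$.
By Pinsker's inequality, their total variation distance is at most $\delta$.
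This gives \eqref{eqn:Ak}, and we conclude as before.
\end{proof}

\appendix

\section{Construction of flat functions}\label{sec:flat}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We use \cite[Theorem~1.3.5]{Hor}: if $s_0\ge s_1\ge\cdots>0$ has finite sum $s$, then the infinite convolution of the uniform densities on the intervals $[0,s_j]$ is a smooth probability density $g$, supported in $[0,s]$, with $|g^{(q)}|\le2^q/(s_0\cdots s_q)$ for all $q\ge0$.

The sequence $\mu_q:=M_{q-1}/M_q$ is non-increasing and summable, so $q\mu_q\to0$.
Given $q_0\ge1$, take $s_j:=\mu_{\max\{j,q_0\}}$.
Then $s=q_0\mu_{q_0}+\sum_{j\ge q_0}\mu_j$, which tends to $0$ as $q_0\to\infty$.
For $q\ge q_0$ we have $s_0\cdots s_q=\mu_{q_0}^{q_0+1}M_{q_0}/M_q$.
Hence there are smooth probability densities $g$ with arbitrarily short support and with $\sup_q\sup|g^{(q)}|/(2^qM_q)<\infty$.

For (i), convolve such a density, with short enough support, with the indicator of a small interval centered at $c$.
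This gives $\chi$.
The $q$th derivative of $(w-c)\chi(w)$ is $(w-c)\chi^{(q)}+q\chi^{(q-1)}$, so this function has finite norm because $qM_{q-1}\le M_q$.

For (ii), translate $g$ so that the minimum of its support is $0$, and put $\varphi(x):=\int(x-r)_+\,g(r)\,dr$.
Then $\varphi''=g\ge0$, and $\varphi(x)>0$ exactly when $x>0$.
The function $\varphi_J(x):=\varphi(x-\max J)+\varphi(\min J-x)$ has the required properties.
\end{proof}

\end{document}
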